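\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\off}{off}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Bin}{Bin}

\title{Closing Flow Shop up to logarithmic factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How far can the optimal makespan of a flow shop exceed the maximum machine
load? We answer this question, studied since 1974, up to a factor
polylogarithmic in the size of the instance.

Suppose there are $n$ jobs and $m$ machines, the largest load is $M$, and the
longest operation takes time $K$. The classical algorithms of Sevastyanov and
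B\'ar\'any give makespan $M+O(m^2K)$. We obtain $M+O(mK\log^{17}(mn))$ in
randomized polynomial time, while $M+(m-1)K$ can be necessary. The result
extends to job shops. The earlier flow shop bounds use permutation schedules,
and we show that these can require makespan $M+\Omega(m^{3/2}K)$.
\end{abstract}

\section{Introduction}
Our subject is the nonpreemptive flow shop problem $F\|C_{\max}$. Each of $n$
jobs passes through machines $1,\dots,m$ in this order, and job $j$ occupies
machine $i$ for an uninterrupted period of length $p_{ij}\ge0$. A machine
handles one job at a time. Jobs may wait between machines and may overtake one
another. If all machines use the same order of jobs, we speak of a
\emph{permutation schedule}. The goal is to minimize the \emph{makespan}, the
time at which the last job ends.

Put $M=\max_i\sum_jp_{ij}$ and $K=\max_{i,j}p_{ij}$. No schedule ends before
time $M$. Belov and Stolin~\cite{BS74} and Sevastyanov (see~\cite{Sev94})
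discovered that makespan $M+\varphi K$ is always attainable with a multiplier
$\varphi$ that depends only on $m$. The instance with all $p_{ij}=K$ shows that
$\varphi\ge m-1$. The classical upper bounds are quadratic in $m$, and the right
order of $\varphi$ has remained open. Accounts of this line of work are given
in~\cite{Sev94,LS20}.

\paragraph{Main result.}
For $m\ge2$, let $\varphi(m,n)$ be the smallest multiplier that is valid for all
flow shops with $m$ machines and $n$ jobs. Theorem~\ref{th:main} gives
\[
  m-1\le\varphi(m,n)\le O\bigl(m\log^{17}(mn)\bigr).
\]
In particular, $\varphi(m,n)=m^{1+o(1)}$ whenever $n\le\exp(m^{o(1)})$. The same
upper bound holds when each job visits the machines in its own order.
Overtaking is essential: Theorem~\ref{th:perm} exhibits flow shops with
$n\le m^2$ in which every permutation schedule needs a multiplier
$\Omega(m^{3/2})$.

The exponent $17$ comes from crude estimates. Unlike the quadratic bounds, ours
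depends on $n$, and they remain better when $n$ is exponential in $m$. We do not
know whether this dependence can be removed.

\paragraph{Previous additive bounds.}
Each row of the table guarantees makespan at most $M+\varphi K$.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}ll@{}}
\hline
Source & Multiplier $\varphi$\\
\hline
B\'ar\'any~\cite{Bar81} & $O(m^2)$\\
Sevastyanov, see~\cite{Sev94} & $m(m-1)$\\
Sevastyanov~\cite{Sev95} & $m^2-3m+3+\frac1{m-2}$\\
Consequence of Banaszczyk~\cite{Ban12} & $O\bigl(m^{3/2}\sqrt{\log(mn)}\bigr)$\\
This work & $O\bigl(m\log^{17}(mn)\bigr)$\\
\hline
\end{tabular}
\end{center}
The first four rows order the jobs by a version of the Steinitz lemma and pay
the error of this order once per machine. Such rearrangement bounds are still
improving, and the Euclidean Steinitz problem was solved recently~\cite{OAI26}.
By Theorem~\ref{th:perm}, no improvement can take this method below $m^{3/2}$.

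\paragraph{Related algorithms.}
In a job shop, each job has its own route of at most $\mu$ operations. Here
Sevastyanov~\cite{Sev86} exceeds $M$ by $O(m\mu^3)$ times the longest operation.
Shmoys, Stein, and Wein~\cite{SSW94} construct in polynomial time a schedule of
makespan
\begin{equation}\label{eq:ssw}
  O\bigl((M+J)\log^2(2m\mu)\bigr),
\end{equation}
where $J$ is the largest total length of a job. For packet routing, Leighton,
Maggs, and Rao~\cite{LMR94} obtain $O(M+J)$. These two results lose a factor in
front of $M$, so they do not bound $\varphi$. Potts, Shmoys, and
Williamson~\cite{PSW91} showed that permutation schedules can be worse than
optimal ones by a ratio $\Omega(\sqrt m)$. Theorem~\ref{th:perm} is an additive
counterpart of their result.

\paragraph{Removing the polynomial factor.}
Our starting point is the recent open shop algorithm of Cherniavskii, Koshelev,
Kupavskii, Moiseev, Ozhegov, and Shekhovtsov~\cite{CKK26}. They distribute
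operations among time cells by recursive division, and they bias each division
so that it cancels the load error inherited from the earlier ones. We use this
compensation to keep the load of every cell almost exactly correct throughout
the recursion.

In an open shop the bias can be chosen separately on each machine. In a flow
shop, two consecutive operations of a job can be moved separately only if the
job waits between them. We therefore move \emph{pieces} of jobs rigidly. The
error made by moving a piece can be cancelled by biasing other pieces, provided
that its load vector is well represented among theirs. If it is not, we cut the
piece in two and insert a wait. A determinant argument shows that this is rarely
necessary: at a typical moment, only $m\log^{O(1)}(mn)$ jobs with long waits are
in progress.

Several ingredients are borrowed. Waits at nested scales come from packet
routing~\cite{LMR94,Rot13}. Cyclic schedules with a stock of unfinished jobs are
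used by Dai and Weiss~\cite{DW02}. Lemma~\ref{lem:peel} is a form of outlier
removal~\cite{DV04}, analyzed with the determinant potential for ridge leverage
scores~\cite{CMP20}. Our refinement step is the subdivision rule for B-splines.

\paragraph{Organization.}
In Section~\ref{sec:main} we derive the main theorem from a cell assignment
lemma (Lemma~\ref{lem:cells}). Section~\ref{sec:split} decides where to cut the
jobs, and Section~\ref{sec:cells} carries out the recursion that proves
Lemma~\ref{lem:cells}. Section~\ref{sec:perm} treats permutation schedules.

\section{Main Theorem}
\label{sec:main}

We work with a general job shop with $m$ machines and $n$ jobs. A job is a
sequence of at most $\mu$ operations, to be performed in the given order.
Operation $o$ needs time $p_o\ge0$ on a specified machine. Let $p_{ij}$ be the
total time that job $j$ needs on machine $i$, and define $M$ and $K$ as before.
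A flow shop has $\mu=m$.

\begin{theorem}\label{th:main}
Every job shop has a nonpreemptive schedule of makespan
\[
  M+O\bigl((m+\mu)K\log^{17}(2mn\mu)\bigr).
\]
A randomized algorithm finds such a schedule in expected polynomial time.
\end{theorem}

The case $K=0$ is trivial, so we rescale time to get $K=1$. Then $1\le M\le n$.
By adding operations of length zero, we may assume that $\mu$ is a power of two
and that every job has exactly $\mu$ operations. Let $N$ be the least power of
two that is at least $m$, $n$, $\mu$, and a sufficiently large absolute
constant. Put $\lambda=\log_2N$. Finally, let $G$ be the power of two with
$G\le M<2G$.

\paragraph{Cells.}
We first build a fractional cyclic schedule. Its time slots, called
\emph{cells}, are indexed by $\Z$, and cells that are congruent modulo $G$ share
their capacity. Operation $o$ receives an interval of cells $W_o$, its
\emph{window}, and a probability distribution $\pi_o$ on $W_o$. The \emph{load}
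of machine $i$ at the residue $t$ is
\[
  \sum_{o\text{ on machine }i}p_o\,\pi_o(t+G\Z).
\]
The \emph{span} of a job is the number of cells in the shortest interval that
contains all its windows.

\begin{restatable}[Cell assignment]{lemma}{cellslemma}
\label{lem:cells}
In expected polynomial time one can find windows $W_o$ and distributions $\pi_o$
with the following properties.
\begin{itemize}
\item \emph{Balance.} Every machine has load at most $(M+1)/G$ at every residue.
\item \emph{Order.} If $o$ precedes $o'$ in a job, then
  $\min W_{o'}\ge\max W_o+2$.
\item \emph{Short spans.} For some $\sigma=O(\mu\lambda^2)$, the spans that
  exceed $\sigma$ sum to $O(mG\lambda^{15})$.
\end{itemize}
\end{restatable}

To deduce the theorem, we cut the cycle open and postpone the jobs that cross
the cut.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take the assignment given by Lemma~\ref{lem:cells}. Put $h=(M+1)/G$, so that
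$1\le h\le3$.

\paragraph{Cutting the cycle.}
For $t\in\{0,\dots,G-1\}$, partition $\Z$ into the blocks $[t+kG,t+(k+1)G)$.
Call a job \emph{crossing} if its windows do not all lie in one block. A job of
span $s$ is crossing for at most $s$ values of $t$. We can therefore fix $t$ so
that only $O(m\lambda^{15})$ jobs of span greater than $\sigma$ are crossing.
Each of them needs time at most $1$ on any machine.

The other crossing jobs use only the at most $2\sigma$ residues nearest to the
block boundary. By balance, together they need time at most $2\sigma h$ on any
machine. Thus the crossing jobs form a job shop with maximum load
$O((m+\mu)\lambda^{15})$ and with jobs of length at most $\mu$.
By~\eqref{eq:ssw}, they can be scheduled within time $O((m+\mu)\lambda^{17})$.
We run them last. It remains to finish the other jobs by time $M+2$.

\paragraph{Scheduling the other jobs.}
Identify each block with $\{0,\dots,G-1\}$, and identify cell $u$ with the time
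interval $[uh,(u+1)h]$. Each window becomes a time interval
$[s_o,d_o]\subseteq[0,M+1]$. We call $s_o$ the release time and $d_o$ the
deadline. By balance, every machine can process its operations preemptively
inside their windows.

On each machine we now apply Jackson's rule: whenever the machine is free, it
starts a released operation with the earliest deadline, if there is one. The
following standard argument shows that every operation $o$ ends by $d_o+1$.
Consider the longest run of consecutively processed operations that ends with
$o$, has no idle time, and has all deadlines at most $d_o$. Say that it starts
at time $s$. If it directly follows another operation, that operation has a
later deadline and started no earlier than $s-1$. Otherwise the machine was idle
just before $s$, or $s=0$. In every case, no operation of the run was released
before $s-1$. The preemptive schedule thus fits the whole run into $[s-1,d_o]$,
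so the run ends by $d_o+1$.

By the order property, the next operation of the same job is released no earlier
than $d_o+h\ge d_o+1$. Hence the schedule is feasible, and it ends by time
$M+2$.
\end{proof}

\section{Splitting Lemma}
\label{sec:split}

Throughout the next two sections we use the parameters
\[
  r=8\lambda,\qquad R=(r+2)(2\lambda+2),\qquad
  \delta=N^{-12},\qquad \eta=c_0\lambda^{-6},
\]
where $c_0>0$ is a small absolute constant. We write $\preceq$ for the positive
semidefinite order. Each matrix below is formed from the identity and a family
of at most $N^2$ vectors, and we may restrict it to the span of that family.

We need the matrix Bernstein inequality~\cite[Theorem~1.4]{Tro12} in the
following form. Let $Q$ be positive definite of order at most $N^2$. Let $X$ be
a sum of independent random matrices $X_k$ with $0\preceq X_k\preceq\beta Q$,
and assume $\E X\preceq Q$. Then, for $0<t\le1$,
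\begin{equation}\label{eq:bern}
  \Pr\bigl[-tQ\preceq X-\E X\preceq tQ\bigr]\ge1-2N^2e^{-t^2/(3\beta)}.
\end{equation}

The first lemma says that, after a few deletions, every vector of a family is
well represented by the family.

\begin{lemma}[Peeling]\label{lem:peel}
Consider at most $N^2$ vectors of Euclidean norm at most $N$, all within
distance $N^{-7}$ of a subspace of dimension at most $2mR$. Let $0<\theta\le1$.
One can delete at most $B/\theta$ of them, where $1\le B=O(m\lambda^9)$, so that
the remaining family $\C$ satisfies
\[
  vv^\top\preceq\frac\eta2\Bigl(\delta I+\theta\sum_{w\in\C}ww^\top\Bigr)
  \qquad\text{for all }v\in\C.
\]
\end{lemma}

\begin{proof}
Let $Q$ be the matrix in parentheses for the current family. The condition for
$v$ is equivalent to $v^\top Q^{-1}v\le\eta/2$. As long as some vector violates
it, delete that vector. This multiplies $\det Q$ by
$1-\theta v^\top Q^{-1}v<e^{-\theta\eta/2}$.

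We always have $\det(Q/\delta)\ge1$. At the start, every eigenvalue of
$Q/\delta-I$ is at most $N^4/\delta=N^{16}$. Apart from the $2mR$ largest, these
eigenvalues sum to at most $N^2N^{-14}/\delta=1$. So initially
\[
  \ln\det(Q/\delta)\le2mR\ln(1+N^{16})+1=O(m\lambda^3),
\]
and there are $O(m\lambda^3/(\theta\eta))$ deletions.
\end{proof}

\paragraph{Pieces and profiles.}
Every job is a \emph{piece}. A piece with more than one operation is the
\emph{parent} of two further pieces, its first half and its second half. A
\emph{scale} is one of the numbers $1,2,4,\dots,G$. A \emph{plan} gives each
piece $P$ a scale $\tau(P)$ that is at most the scale of its parent. In the
recursion, $P$ will move as a whole down to scale $\tau(P)$. For a scale $L$,
let $\A_L$ be the set of inclusion-maximal pieces with $\tau(P)\le L$. These
pieces are disjoint, and $\A_G$ is the set of jobs.

A plan determines an \emph{offset} $\off_P(o)$ for each operation $o$ of a piece
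$P$. We write $\len(P)$ for the largest of them. If $P$ is a single operation,
its offset is $0$. Otherwise, let $P_1$ and $P_2$ be the halves of $P$. The
operations of $P_1$ keep their offsets. Those of $P_2$ have their offsets
increased by the least multiple of $\tau(P)$ that is at least
$\len(P_1)+(r+1)\tau(P)$. Summing over the pieces contained in $P$, we get
\begin{equation}\label{eq:len}
  \len(P)\le(r+2)\sum_{P'\subseteq P}\tau(P').
\end{equation}

Let $\kappa_L$ be the distribution of a sum of $r$ independent variables, each
uniform on $\{0,\dots,L-1\}$. The \emph{profile} of $P$ at scale $L$ is the
vector $f_{P,L}\in\ell_2([m]\times\Z)$ given by
\[
  f_{P,L}(i,t)=\sum_{o\in P\text{ on machine }i}p_o\,\kappa_L\bigl(t-\off_P(o)\bigr).
\]
Separating the leading binary digit of each uniform variable shows that
\begin{equation}\label{eq:refine}
  \kappa_{2L}\text{ is the convolution of $\kappa_L$ with the law of }
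  L\cdot\Bin(r,\tfrac12).
\end{equation}

\begin{lemma}[Splitting]\label{lem:split}
In expected polynomial time one can find a plan with the following properties.
\begin{itemize}
\item[(a)] If $\tau(P)<G$, then $\len(P)\le(R-r-2)\tau(P)$.
\item[(b)] For every scale $L<G$ and every $P\in\A_L$,
\[
  f_{P,L}f_{P,L}^\top\preceq\eta Q_L,\qquad\text{where}\quad
  Q_L=\delta I+\frac LG\sum_{P'\in\A_L}f_{P',L}f_{P',L}^\top.
\]
\item[(c)] There are $\rho_j\ge0$ with $\sum_j\rho_j=O(mG\lambda^{13})$ such
that every job $j$ satisfies $\len(j)+(r+1)\tau(j)\le2R(\mu+\rho_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
A \emph{level} consists of all pieces with a given number of operations. We
treat the levels in increasing order of this number. Along with $\tau(P)$ we
choose a number $\rho(P)\in[0,G]$, which will be a lower bound for the scale of
the parent. Put $\Lambda_0(P)=1$ for a single operation and
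$\Lambda_0(P)=\Lambda(P_1)+\Lambda(P_2)$ for a piece with halves $P_1,P_2$,
where always
\[
  \Lambda(P)=\Lambda_0(P)+\rho(P).
\]
Let $\tau_0(P)$ be the least scale that is at least $\min\{G,\Lambda_0(P)\}$.

\paragraph{Treating one level.}
Pieces with $\tau_0(P)=G$ get $\tau(P)=G$ and $\rho(P)=0$. The other pieces are
initially \emph{open}. We perform $2\lambda$ rounds, indexed by
$T=G/N^2,\,2G/N^2,\,4G/N^2,\dots,G/2$.

In round $T$, every open piece gets the tentative scale $\max\{T,\tau_0(P)\}$,
which determines its offsets. We group the open pieces by their tentative scale
$\tau$. There are at most $\lambda$ groups. In each group we apply
Lemma~\ref{lem:peel} to the profiles $f_{P,\tau}$ with $\theta=T/G$; its
hypotheses are checked below. The deleted pieces stay open. The remaining pieces
of the group form a \emph{class}, and their scale becomes final. Each of them
independently draws $\rho(P)\in\{2T,4T,\dots,G\}$ so that
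\begin{equation}\label{eq:rho}
  \Pr[\rho(P)>L]=T/L\qquad\text{for }L=T,2T,4T,\dots,G/2.
\end{equation}
Pieces that are still open after the last round get $\tau(P)=\rho(P)=G$.

In all cases $\tau_0(P)\le\tau(P)\le\max\{\tau_0(P),\rho(P)\}\le2\Lambda(P)$.
The parent $\widehat P$ of $P$ has
$\Lambda_0(\widehat P)\ge\Lambda_0(P)+\rho(P)$, and therefore
\begin{equation}\label{eq:parent}
  \tau(\widehat P)\ge\max\{\tau_0(P),\rho(P)\}\ge\tau(P).
\end{equation}
So we obtain a plan.

\paragraph{Property (a) and the hypotheses of Lemma~\ref{lem:peel}.}
The values of $\Lambda$ on the subpieces of $P$ in any one lower level sum to at
most $\Lambda_0(P)$. Hence $\sum_{P'\subsetneq P}\tau(P')\le2\lambda\Lambda_0(P)$.
If $P$ has a tentative or final scale $\tau<G$, then $\Lambda_0(P)\le\tau$,
and~\eqref{eq:len} gives
\[
  \len(P)\le(r+2)(2\lambda+1)\tau=(R-r-2)\tau.
\]
This proves (a). It also shows that $f_{P,\tau}$ is supported on
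$[m]\times[0,R\tau)$.

View the second coordinate modulo $R\tau$. Then $f_{P,\tau}$ is the convolution
of $\kappa_\tau$ with a vector of norm at most $\mu\le N$. For
$R\le|k|\le R\tau/2$, the $k$th Fourier coefficient of $\kappa_\tau$ has modulus
at most
\[
  \Bigl(\tau\,\Bigl|\sin\frac{\pi k}{R\tau}\Bigr|\Bigr)^{-r}
  \le\Bigl(\frac R{2|k|}\Bigr)^r\le2^{-r}=N^{-8}.
\]
So $f_{P,\tau}$ has norm at most $N$ and lies within $N^{-7}$ of the space of
vectors with frequencies $|k|<R$. That space has dimension at most $2mR$.

\paragraph{Property (b).}
Fix a class $\C$ of scale $\tau$, formed in round $T$, and a scale $L$ with
$\tau\le L<G$. Write $v_P=f_{P,\tau}$ and
\[
  Q=\delta I+\frac TG\sum_{P\in\C}v_Pv_P^\top,\qquad
  X=\frac LG\sum_{P\in\C:\ \rho(P)>L}v_Pv_P^\top.
\]
By~\eqref{eq:rho}, $\E X=Q-\delta I$. Apply~\eqref{eq:bern} with $\beta=\eta/2$
and $t=1/2$. With probability at least $3/4$, we have $\delta I+X\succeq Q/2$
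for all of the at most $2\lambda^3$ pairs $(\C,L)$ of the level. Then
\begin{equation}\label{eq:marked}
  v_Pv_P^\top\preceq\eta(\delta I+X)\qquad\text{for all }P\in\C.
\end{equation}

By~\eqref{eq:refine}, $f_{P,L}=Sv_P$, where $S$ is convolution with a
probability distribution that does not depend on $P\in\C$. In particular,
$SS^\top\preceq I$. By~\eqref{eq:parent}, every piece that appears in $X$
belongs to $\A_L$. Multiplying~\eqref{eq:marked} by $S$ on the left and by
$S^\top$ on the right thus gives $f_{P,L}f_{P,L}^\top\preceq\eta Q_L$. This
proves (b), since every piece of $\A_L$ lies in a class of scale at most $L$.

\paragraph{Property (c).}
At the start of round $T$, at most $2\lambda BG/T$ pieces are open. For the
first round this holds because a level has at most $N^2=G/T$ pieces. For later
rounds it follows from Lemma~\ref{lem:peel}, applied in round $T/2$. Likewise,
at most $2\lambda B$ pieces are open at the end. A piece that joins a class in
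round $T$ has $\E\rho(P)\le2T\log_2(G/T)\le4\lambda T$. So the sum of $\rho(P)$
over the level has expectation at most $18\lambda^3BG$.

With probability at least $1/4$, this sum is at most $36\lambda^3BG$ and all the
inequalities~\eqref{eq:marked} hold. We redraw the numbers $\rho(P)$ of the
level until this happens, and only then go to the next level.

Let $\rho_j$ be the sum of $\rho(P)$ over all pieces of job $j$. There are at
most $\lambda+1$ levels, so $\sum_j\rho_j=O(\lambda^4BG)=O(mG\lambda^{13})$.
Moreover, $\Lambda(j)=\mu+\rho_j$. By~\eqref{eq:len} we have
$\len(j)\le2(r+2)(\lambda+1)\Lambda(j)=R\Lambda(j)$, and also
$(r+1)\tau(j)\le R\Lambda(j)$.
\end{proof}

\section{Recursive Division}
\label{sec:cells}

We can now construct the assignment that was used in Section~\ref{sec:main}.

\cellslemma*

\begin{proof}[Proof of Lemma~\ref{lem:cells}]
Fix a plan from Lemma~\ref{lem:split}. At any moment, each operation $o$ has a
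position $a\in\Z$, a scale $L$, and a parameter $x\in[0,1]$. Its distribution
$\pi_o$ is the convolution of $\kappa_L$ with the law of $a+L\cdot\Ber(x)$. Its
window is
\[
  W_o=[a,\ a+(r+1)L-r].
\]
Initially, $a$ is the offset of $o$ in its job, $L=G$, and $x=1/2$. Since
$\kappa_G$ is uniform modulo $G$, all loads are initially at most $M/G$.

We perform one step for each scale $L=G/2,G/4,\dots,1$. Step $L$ changes only
the operations in the pieces of $\A_L$. Before it, every $P\in\A_L$ satisfies
the following invariant.
\begin{itemize}
\item[(I1)] The operations $o\in P$ have scale $2L$, a common parameter $x_P$,
and positions $a_P+\off_P(o)$, where $a_P\in2L\Z$.
\end{itemize}

\paragraph{The draw.}
Each $P\in\A_L$ draws a uniform colour $\chi_P\in\{0,1\}$ and a number
\[
  \xi_P=2\Ber(x_P)+\Bin(r-1,\tfrac12)\in\{0,\dots,r+1\},
\]
with all choices independent. Its operations move forward by $L\xi_P$ and
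receive scale $L$ and parameter $1/2$. Write $a'_P=a_P+L\xi_P$.
By~\eqref{eq:refine}, the draw preserves each $\pi_o$ in expectation.

The correction described below changes only the common parameter of each piece.
So (I1) holds at the next step: a piece of $\A_{L/2}$ lies in some $P\in\A_L$,
and its offset in $P$ is a multiple of $L$, because all its ancestors inside $P$
have scale $L$. The same argument gives (I1) at the first step.

\paragraph{Order and spans.}
Since $0\le\xi_P\le r+1$, each new window is contained in the old one. Let $o$
precede $o'$ in a job, and let $P$ be the smallest piece that contains both.
After step $\tau(P)$, or initially if $\tau(P)=G$, both operations have scale
$\tau(P)$, and their positions differ by at least $(r+1)\tau(P)$. From then on,
\begin{equation}\label{eq:order}
  \min W_{o'}\ge\max W_o+r.
\end{equation}
This gives the order property. In the same way, the final span of job $j$ is at
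most $\len(j)+(r+1)\tau(j)\le2R(\mu+\rho_j)$. Take $\sigma=4R\mu$. A span larger
than $\sigma$ is at most $4R\rho_j$, so these spans sum to $O(mG\lambda^{15})$.
Only balance is left to prove.

\paragraph{The correction.}
In step $L$, write $f_P=f_{P,L}$. For a vector $f$, let $f^a$ be its translate
by $a$ cells, with the entries in each residue class modulo $G$ added together.
Put $\nabla_af=f^{a+L}-f^a$. After the draw, the contribution of $P$ to the
loads is
\[
  \tfrac12\bigl(f_P^{a'_P}+f_P^{a'_P+L}\bigr)
  =f_P^{a_P}+\sum_{k=0}^{r+1}\gamma_k(\xi_P)\,\nabla_{a_P+kL}f_P,
\]
where $\gamma_k(\xi)=\mathbf 1[\xi>k]+\frac12\mathbf 1[\xi=k]$. Before the draw,
its contribution was the expectation of this vector. For $b\in L\Z/G\Z$, put
\[
  c_{P,b}=\sum_{\substack{0\le k\le r+1\\ a_P+kL\equiv b}}
  \bigl(\gamma_k(\xi_P)-\E\gamma_k(\xi_P)\bigr).
\]
Then $\E c_{P,b}=0$ and $|c_{P,b}|\le r+2$. The draw changes the loads by
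$\sum_b\nabla_b\bigl(\sum_Pc_{P,b}f_P\bigr)$.

Replacing the parameter $1/2$ of $P$ by $1/2+y_P$ adds $y_P\nabla_{a'_P}f_P$ to
the loads. So the error at $b$ can be cancelled by the pieces that land at $b$.
To gain independence, we let each colour cancel the error of the other. For each
pair $(b,\chi)$, let $H$ be the set of $P\in\A_L$ with $a'_P\equiv b$ and
$\chi_P=\chi$. Put
\[
  X(L,b,\chi)=\sum_{P\in H}f_Pf_P^\top,\qquad Z=\delta I+X(L,b,\chi),\qquad
  e=\sum_{P:\ \chi_P\ne\chi}c_{P,b}f_P,
\]
and choose
\[
  y_P=-f_P^\top Z^{-1}e\qquad\text{for }P\in H.
\]
The part of $e$ that is not cancelled equals
\begin{equation}\label{eq:residual}
  e+\sum_{P\in H}y_Pf_P=\delta Z^{-1}e.
\end{equation}
For the sake of the running time, we round each $y_P$ towards zero to a multiple
of $\delta$ before using it.

Let $\varepsilon=1/(12\lambda)$. We call the step \emph{successful} if
\begin{equation}\label{eq:success}
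  Z\succeq Q_L/4\ \text{ for all }(b,\chi),
  \qquad\text{and}\qquad
  |y_P|\le\varepsilon\ \text{ for all }P\in\A_L.
\end{equation}
After an unsuccessful step we restart the recursion. Each step uses rational
linear algebra of polynomial size.

\paragraph{Balance.}
Suppose that all steps are successful. By Lemma~\ref{lem:split}(b),
$\|Z^{-1/2}f_P\|_2\le2\sqrt\eta$ for every $P\in\A_L$. As $Z\succeq\delta I$, the
vector~\eqref{eq:residual} has norm at most
\[
  \sqrt\delta\,\|Z^{-1/2}e\|_2\le N^{-6}\cdot N^2(r+2)\cdot2\sqrt\eta\le N^{-4}.
\]
By Lemma~\ref{lem:split}(a), it is supported on $[m]\times[0,RL)$. Its image
under $\nabla_b$ therefore changes any one load by at most $2RN^{-4}$. There are
at most $4G\le4N$ triples $(L,b,\chi)$. Rounding the $y_P$ changes any load by
at most $2\delta N^2$ per step. In total, each load changes by at most
$8RN^{-3}+2\lambda\delta N^2\le1/N\le1/G$. This is the balance property.

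\paragraph{The first condition in~\eqref{eq:success}.}
It remains to show that all steps succeed with probability at least $1/2$. Fix
a triple $(L,b,\chi)$. At each moment up to the end of the draw in step $L$, its
\emph{forecast} $Y$ is the expectation of $X(L,b,\chi)$ when the recursion is
continued from the current state with all later corrections equal to zero. We
show that, with high probability, all forecasts keep the following invariant.
\begin{itemize}
\item[(I2)] $-Q_L/4\preceq Y-(Q_L-\delta I)/2\preceq Q_L/4$.
\end{itemize}
This implies $Y\preceq Q_L$. After the draw in step $L$ we have $Y=X(L,b,\chi)$,
and then (I2) gives $Z\succeq Q_L/4$.

Without corrections, the position $a'_P$ of a piece $P\in\A_L$ is a constant plus
a sum of independent terms. Among these is a term $L'\cdot\Ber(1/2)$ for each
scale $L'=L,\dots,G/2$. Hence $a'_P$ is uniform on $L\Z/G\Z$, and initially
$Y=(Q_L-\delta I)/2$.

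Consider the correction in a successful step $L'>L$. For each $P\in\A_L$, it
changes the parameter of one coin on which $a'_P$ depends, from $1/2$ to a value
within $\varepsilon$ of $1/2$. The probability that $a'_P\equiv b$ is thus
multiplied by a factor in $[1-2\varepsilon,1+2\varepsilon]$. So the change in
$Y$ lies between $-2\varepsilon Q_L$ and $2\varepsilon Q_L$.

Consider next the draw in a step $L'\ge L$, conditionally on the past. The new
forecast has the old one as its mean. It is a sum of independent matrices, one
for each $P'\in\A_{L'}$, namely the contribution of the pieces $P\in\A_L$ inside
$P'$. In every continuation, the positions $a'_P$ of these pieces are distinct
by~\eqref{eq:order}. They lie in an interval of $RL'$ cells, by
Lemma~\ref{lem:split}(a) and because windows only shrink. So at most $R$ of them
are congruent to $b$. By Lemma~\ref{lem:split}(b), the matrix of $P'$ is at most
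$R\eta Q_L$. Now apply~\eqref{eq:bern} with $\beta=R\eta=O(\lambda^{-4})$ and
$t=\varepsilon$. Except with probability $N^{-10}$, the change in $Y$ lies
between $-\varepsilon Q_L$ and $\varepsilon Q_L$.

There are at most $\lambda$ steps, and $3\varepsilon\lambda=1/4$. Hence (I2)
holds as long as none of these exceptional events has occurred and all
corrections so far were at most $\varepsilon$ in absolute value.

\paragraph{The second condition in~\eqref{eq:success}.}
Fix a state before step $L$ that satisfies (I2), and fix $P^*\in\A_L$. Condition
on all colours, and on $\xi_P$ for all pieces of the colour $\chi$ of $P^*$.
This determines the residue $b$ of $a'_{P^*}$ and the matrix $Z$ of the pair
$(b,\chi)$. Suppose $Z\succeq Q_L/4$, and put $w=Z^{-1}f_{P^*}$. Then
\[
  w^\top Q_Lw\le4f_{P^*}^\top Z^{-1}f_{P^*}\le16\eta,
  \qquad
  y_{P^*}=-\sum_{P:\ \chi_P\ne\chi}c_{P,b}\,\langle f_P,w\rangle.
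\]
The terms of the last sum are independent and have mean zero.

Let $\mathcal N$ be the set of $P\in\A_L$ with $a_P+kL\equiv b$ for some
$0\le k\le r+1$. Only these pieces can have $c_{P,b}\ne0$. Each of them is
certain to land at one of the residues $b+kL$ with $|k|\le r+1$. So
$\sum_{P\in\mathcal N}f_Pf_P^\top$ is bounded by the sum of the forecasts, taken
before the draw, for these residues and both colours. By (I2), it is at most
$2(2r+3)Q_L$. Therefore
\[
  \sum_{P\in\mathcal N}(r+2)^2\langle f_P,w\rangle^2
  \le32(r+2)^2(2r+3)\eta=O(c_0\lambda^{-3}).
\]
Hoeffding's inequality gives
$\Pr[|y_{P^*}|>\varepsilon]\le2e^{-\Omega(\lambda/c_0)}\le N^{-10}$, if $c_0$ is
small enough.

Each step involves at most $4N$ forecasts and $N^2$ pieces. By the union bound,
the probability that some step is unsuccessful is at most
$\lambda(4N+N^2)N^{-10}<1/2$.
\end{proof}

\section{Permutation Schedules}
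\label{sec:perm}

Finally, we show that a single order of the jobs cannot give the bound of
Theorem~\ref{th:main}. The example combines a Kashin-type matrix~\cite{Kas77}
with the half-integrality argument familiar from lower bounds for the Steinitz
lemma.

\begin{theorem}\label{th:perm}
For every sufficiently large $m$, there is a flow shop with $m$ machines and at
most $m^2$ jobs in which every permutation schedule has makespan
$M+\Omega(m^{3/2}K)$.
\end{theorem}

\begin{proof}
Let $d=\lfloor m/2\rfloor-1$ and $q=2\lfloor cd\rfloor$, where $c>0$ is a small
constant. We first recall why there is a matrix $A\in\{-1,1\}^{d\times q}$ with
\begin{equation}\label{eq:kashin}
  \|Ay\|_1\ge\tfrac d5\|y\|_2\qquad\text{for all }y\in\mathbb R^q.
\end{equation}
Choose the entries independently and uniformly. For a unit vector $y$, the $d$
numbers $|(Ay)_k|$ are independent and subgaussian, with means in
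$[1/\sqrt3,1]$. So $d/2\le\|Ay\|_1\le2d$ with probability $1-e^{-\Omega(d)}$.
For small $c$, some $A$ satisfies this on all points of a $\frac18$-net of the
unit sphere of size at most $17^q$. On the whole sphere we then get
$\|Ay\|_1\le16d/7$, and hence $\|Ay\|_1\ge d/2-2d/7>d/5$.

Take $d$ copies of each column of $A$, and $dq$ copies of the \emph{filler}
$-A\mathbf 1/q$. These $n=2dq$ vectors lie in $[-1,1]^d$ and sum to zero. Each
vector $w$ defines a job. For $k\in[d]$, the job takes time $(2+w_k)/3$ on
machine $2k$ and time $(2-w_k)/3$ on machine $2k+1$. On the other machines,
including $1$ and $m$, it takes time $2/3$. Thus $K=1$ and $M=2n/3$.

Fix any order of the jobs. Cut an initial segment of it into $d$ consecutive
blocks, each containing exactly $q/2$ fillers. The vectors of block $s$ sum to
$g_s=Ay_s$, where all coordinates of $y_s$ lie in $\Z+\frac12$.
By~\eqref{eq:kashin},
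\[
  \sum_{s=1}^d\sum_{k=1}^d|g_{s,k}|\ge d^2\sqrt q/10.
\]
The array $(|g_{s,k}|)$ has fewer than $2d$ diagonals $k-s=\text{const}$, so the
sum along one of them is at least $d\sqrt q/20$.

For each entry $(s,k)$ of this diagonal, select the operations of block $s$ on
machine $2k$ if $g_{s,k}\ge0$, and on machine $2k+1$ otherwise. For the jobs
before these blocks select the operation on machine $1$, and for the jobs after
them select the operation on machine $m$. The selected machine never decreases
along the order. A permutation schedule must therefore run the selected
operations one after another. Their total length is at least
$2n/3+d\sqrt q/60=M+\Omega(m^{3/2})$.
\end{proof}

\section*{Statement of AI usage}
The proofs and the text of this paper were produced by an AI model, Claude.

\end{document}
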